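\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Reg}{\operatorname{Reg}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\res}{\mathbin{\llcorner}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Fully Degenerate Quadratic Hessian Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study non-negative $2$-convex solutions of the obstacle problem
$$\sigma_2(D^2u)=\chi_{\{u>0\}}.$$
In $\R^3$ we prove, with no convexity assumption and no condition on the data, that the free boundary is a real analytic surface of positive mean curvature outside a closed set of Hausdorff dimension at most one, and that $u^{2/3}$ is analytic up to this surface. The dimension bound is sharp. There are no exceptional points where $u$ is monotone in a cone of directions. In every dimension, the whole free boundary is analytic if $u$ is convex and $\{u=0\}$ has an interior point.
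\end{abstract}
\maketitle

\section{Introduction}

Let $\sigma_k(A)$ be the $k$-th elementary symmetric function of the eigenvalues of a symmetric matrix $A$. This paper concerns non-negative $2$-convex solutions of
\begin{equation}\label{QH}
\sigma_2(D^2u)=\chi_{\{u>0\}}\qquad\text{in }\Omega\subset\R^n, \tag{QH}
\end{equation}
and their free boundary $\Gamma=\Omega\cap\partial\{u>0\}$.

Problem \eqref{QH} belongs to the family $\sigma_k(D^2u)=\chi_{\{u>0\}}$, in which three cases should be distinguished.
\begin{enumerate}[i.]
\item {\em $k=1$.} This is the classical obstacle problem. The free boundary is analytic near its regular points, by Caffarelli \cite{C} and Kinderlehrer and Nirenberg \cite{KN}. The singular set can have dimension $n-1$.
\item {\em $k=n$.} This is the Monge--Amp\`ere obstacle problem, for which Savin \cite{S} proved $C^{1,1}$ regularity of the free boundary. In the plane, Daskalopoulos and Lee \cite{DL} obtained smooth interfaces for $\det D^2u=u^p$, $0<p<2$. For analyticity in the planar dual problem see G\'alvez, Jim\'enez and Mira \cite{GJM}. Smoothness in all dimensions is due to Huang, Tang and Wang \cite{HTW}. More recent developments are in \cite{JTX,HH,JMSTX}.
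\item {\em $1<k<n$.} The equation degenerates at $\Gamma$, as in the second case, but neither $u$ nor its zero set need be convex. The formation of flat regions was studied by D\'\i az and D\'\i az \cite{DD}. We know of no regularity theorem for their boundaries.
\end{enumerate}
In $\R^3$ the third case consists of \eqref{QH} alone.

Solutions which vanish on a ball grow like the power $3/2$ of the distance to it. As in \cite{DL}, we therefore introduce the {\em pressure} $g=u^{2/3}$. Where it is positive, it satisfies
\begin{equation}\label{QHP}
2g\,\sigma_2(D^2g)+|Dg|^2\Delta g-g_ig_jg_{ij}=\tfrac89 . \tag{QHP}
\end{equation}

\begin{definition}
A point $x_0\in\Gamma$ is {\em regular} if, near $x_0$, the set $\Gamma$ is a real analytic hypersurface, $\{u>0\}$ is one of its two sides, and the restriction of $g$ to this side extends analytically across $\Gamma$ with $Dg\ne0$. Otherwise $x_0$ is {\em singular}.
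\end{definition}

At a regular point \eqref{QHP} reduces to $H|Dg|^3=8/9$, where $H$ is the sum of the principal curvatures of $\partial\{u=0\}$. Hence $H>0$ there, and $u$ is exactly of class $C^{1,1/2}$. Our main result applies to every solution in three dimensions.

\begin{thm}\label{main}
Let $u$ be a solution of \eqref{QH} in an open set $\Omega\subset\R^3$. Then $u\in C^1(\Omega)$, and the singular points of $\Gamma$ form a relatively closed set of Hausdorff dimension at most one.

Moreover, for $x_0\in\Gamma$ and $B_r(x_0)\subset\Omega$, the quantity
$$\Theta(x_0,r)=r^{-3}\int_{\{u>0\}\cap\{|x-x_0|^2+|Du|^2<r^2\}}(\Delta u-\det D^2u)\,dx$$
is non-decreasing in $r$. It tends to $2\pi/3$ as $r\to0$ if $x_0$ is regular. Conversely, there is an absolute constant $\e_0>0$ such that $x_0$ is regular if $\Theta(x_0,r)\le2\pi/3+\e_0$ for one such $r$.
\end{thm}

The solution $u=(x_1^2+x_2^2)/2$ has a line of singular points, so the dimension bound cannot be lowered. The next three results give conditions under which no singular points occur.

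\begin{thm}\label{monotone}
Let $n=3$ and $x_0\in\Gamma$. If $e\cdot Du\ge\delta|Du|$ near $x_0$, for a unit vector $e$ and some $\delta>0$, then $x_0$ is regular.
\end{thm}

\begin{corollary}\label{star}
Let $\Omega=\{\rho<1\}\subset\R^3$, where $\rho$ is homogeneous of degree one, and is positive and $C^2$ away from the origin. Let $u\in C(\overline\Omega)$ be a solution of \eqref{QH} equal to a constant $c>0$ on $\partial\Omega$. If $c^2\max\sigma_2(D^2\rho^2)<1$, then all points of $\Gamma$ are regular, and $\Gamma$ is an analytic radial graph over the sphere.
\end{corollary}

For an ellipsoid centered at the origin, the corollary covers every $c>0$ for which $\{u=0\}$ has more than one point. For the remaining values of $c$ the solution is a quadratic polynomial.

\begin{thm}\label{convex}
Let $n\ge2$ and let $u$ be a convex solution of \eqref{QH} in a convex domain. If $\{u=0\}$ has an interior point, then all points of $\Gamma$ are regular.
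\end{thm}

We do not treat $k\ge3$, or non-convex solutions when $n\ge4$. We also do not determine whether $\{u=0\}$ has density zero at every singular point.

In \cite{DL}, the solution near the interface is measured in the singular metric $dz^2/z+|dx'|^2$, where $z$ is the pressure, and written in coordinates in which the interface is fixed. These coordinates are justified by a priori estimates which use convexity. Here we work with a similar metric, the one induced on the graph of $Du$, which makes sense before anything is known about $\Gamma$. When $n=3$ this graph is special Lagrangian \cite{HL}, a fact which underlies the Hessian estimate of Warren and Yuan \cite{WY}. We show that the graphs of $Du$ and $-Du$ fit together along $\Gamma$ into an area minimizing current {\em without boundary}. Free boundary regularity thereby becomes interior regularity.

Reflection in the conformal structure of the solution was used in the plane in \cite{GJM}. Gradient graphs of non-smooth functions were treated as currents by Fu \cite{F}. Other borrowed arguments are credited where they occur.

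The paper is arranged as follows. In section \ref{s2} we define solutions, state two intermediate theorems, and deduce Theorem \ref{main} from them. These two theorems are proved in sections \ref{s3} and \ref{s4}. Section \ref{s5} contains the proofs of Theorem \ref{monotone} and Corollary \ref{star}, and section \ref{s6} that of Theorem \ref{convex}.

\medskip
{\bf Notation:}
\begin{itemize}
\item $\Omega(u)=\{u>0\}$ and $\Lambda=\{u=0\}$.
\item $x=(x',x_n)$. The symbols $D'$ and $\Delta'$ refer to $x'$.
\item Points of $\R^{2n}$ are written $\zeta=(x,y)$. We set $R(x,y)=(x,-y)$ and $Z=\{y=0\}$, and we identify $Z$ with $\R^n$. A set {\em lies over} $E\subset\R^n$ if it is contained in $E\times\R^n$.
\item $G=\{(x,Du(x)):x\in\Omega(u)\}$, oriented by $dx=dx_1\wedge\dots\wedge dx_n$.
\item $[N]$ is the current of integration over $N$, and $|T|$ is the mass measure of a current $T$. A {\em cycle} in an open set is an integer multiplicity current with locally finite mass and no boundary in that set. Our reference for currents is \cite{Si}.
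\end{itemize}

\section{Weak solutions and the method of reflection}\label{s2}

\subsection{Solutions and the comparison principle}
A $C^2$ function is {\em $2$-convex} if its Hessian lies in the convex cone $\{\sigma_1\ge0,\ \sigma_2\ge0\}$. A continuous function is $2$-convex if it is locally a uniform limit of such functions. We use the following results of Trudinger and Wang \cite{TW}.

\smallskip
\noindent{\bf Theorem [TW].} {\em Each continuous $2$-convex function $v$ has a Hessian measure $\mu[v]$. It equals $\sigma_2(D^2v)\,dx$ if $v\in C^2$, and it is weakly continuous under locally uniform convergence. If $v_1,v_2\in C(\overline O)$ are $2$-convex in a bounded open set $O$, with $\mu[v_1]\ge\mu[v_2]$ in $O$ and $v_1\le v_2$ on $\partial O$, then $v_1\le v_2$ in $O$.}

\begin{definition}
A solution of \eqref{QH} is a continuous $2$-convex function $u\ge0$ with $\mu[u]=\chi_{\{u>0\}}\,dx$.
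\end{definition}

\begin{lem}\label{comparison}
Let $u,v\in C(\overline\Omega)$ be solutions in a bounded domain. If $v\le u$ on $\partial\Omega$, then $v\le u$ in $\Omega$.
\end{lem}
\begin{proof}
On $O=\{v>u\}$ we have $v>0$, so $\mu[v]=dx\ge\mu[u]$. By Theorem [TW], $O$ is empty.
\end{proof}

The Hessian estimate of \cite{WY}, the gradient estimate of \cite{T}, and the Evans--Krylov theorem give the following.

\smallskip
\noindent{\bf Theorem [WY].} {\em If $v$ is a smooth $2$-convex solution of $\sigma_2(D^2v)=1$ in $B_1\subset\R^3$, then each derivative of $v$ is bounded in $B_{1/2}$ in terms of $\sup_{B_1}|v|$.}

\subsection{The singular metric and the gradient graph}
The metric induced on $G$ is $I+(D^2u)^2$. If $u$ behaves like $x_n^{3/2}$, this metric is comparable to
\begin{equation}
ds^2=\frac{dx_n^2}{x_n}+|dx'|^2, \tag{SM}
\end{equation}
the metric of \cite{DL}. Thus one expects $G$ to be regular up to its boundary, even though $D^2u$ is unbounded.

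Let $n=3$ and $\omega=\operatorname{Im}\bigwedge_{k=1}^3(dx_k+i\,dy_k)$. For a smooth function $v$, with $\sigma_k=\sigma_k(D^2v)$, we have
\begin{equation}\label{det}
\det(I+iD^2v)=(1-\sigma_2)+i(\sigma_1-\sigma_3).
\end{equation}
On the graph of $Dv$, the modulus of \eqref{det} is the area element, and $\omega=(\sigma_1-\sigma_3)\,dx$. The form $\omega$ is a calibration, and the planes it calibrates are Lagrangian \cite{HL}. It is invariant under the diagonal action of $SO(3)$, and
\begin{equation}\label{odd}
R^*\omega=-\omega .
\end{equation}

A $3$-cycle $S$ in an open subset of $\R^6$ is {\em special Lagrangian} if it is calibrated by $\omega$. It is then area minimizing. Let $\Reg S$ be the set of points of $\spt S$ near which $\spt S$ is a smooth submanifold, and let $\Sing S=\spt S\setminus\Reg S$. The manifold $\Reg S$ is minimal, hence analytic.

\smallskip
\noindent{\bf Theorem [A].} {\em Let $S$ be an area minimizing $3$-cycle in an open subset of $\R^6$, and let $\zeta_0\in\spt S$.
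\begin{enumerate}[(a)]
\item The ratio $|S|(B_r(\zeta_0))/(\frac43\pi r^3)$ is non-decreasing and at least $1$. If it is at most $1+\e_1$ for some $r$, where $\e_1>0$ is absolute, then $\zeta_0\in\Reg S$.
\item If $v\ge0$ is Lipschitz and weakly subharmonic on $S$, then
$\frac43\pi r^3\,v(\zeta_0)\le\int_{B_r(\zeta_0)}v\,d|S|$.
\item $\Sing S$ has Hausdorff dimension at most one.
\end{enumerate}}

Parts (a) and (b) are the monotonicity formula, Allard's theorem and the mean value inequality \cite{All,Si}. Part (c) is Almgren's theorem \cite{Alm,DLS}. We record one consequence.

\begin{lem}\label{continuation}
Let $S$ be as in Theorem {\rm [A]}, and let $E$ be a connected analytic $3$-dimensional submanifold of the same open set. If $\spt S$ contains a non-empty open subset of $E$, then it contains $E$.
\end{lem}
\begin{proof}
By (c), the set $E\setminus\Sing S$ is connected and dense in $E$. Consider those of its points which have a neighborhood in $E$ contained in $\spt S$. They form a non-empty open subset. This subset is also closed in $E\setminus\Sing S$, because near a point of $\Reg S$ the support is the zero set of analytic functions.
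\end{proof}

\subsection{Regularity via reflection}
Theorem \ref{main} rests on the next two statements.

\begin{thm}[Reflection]\label{reflection}
Let $u$ be a solution of \eqref{QH} in $\Omega\subset\R^3$. Then $u\in C^1(\Omega)\cap C^\infty(\Omega(u))$, and $[\Lambda]+[G]$ is a cycle in $\Omega\times\R^3$. The current $S=[G]-R_\#[G]$ is a special Lagrangian cycle, and
\begin{equation}\label{support}
\spt S=\{(x,\pm Du(x)):x\in\Omega(u)\cup\Gamma\}.
\end{equation}
\end{thm}

\begin{thm}[Regularity at a fold]\label{fold}
Let $n\ge2$, let $u\in C^1(\Omega)\cap C^\infty(\Omega(u))$ be a solution of \eqref{QH}, and let $0\in\Gamma$. Assume that near the origin $\overline G$ is parametrized over a half ball $\{|(x',p)|<r,\ p\ge0\}$ by
\begin{equation}\label{chart}
x=(x',w_p),\qquad y=(-D'w,p),
\end{equation}
and that the points with $p>0$ belong to $G$. Assume that $w(x',p)$ is $C^{2,\alpha}$ up to $p=0$, with $w(x',0)=0$, $Dw(0)=0$ and $D^2w(0)=0$. Then $0$ is a regular point.
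\end{thm}

\begin{proof}[Proof of Theorem \ref{main}]
Let $x_0\in\Gamma$. By \eqref{support}, $(x_0,0)\in\spt S$. We claim that $x_0$ is regular if and only if $(x_0,0)\in\Reg S$.

If $x_0$ is regular, let $g$ denote the analytic extension of the pressure. Near $(x_0,0)$ the support of $S$ is $\{(x,\frac32sDg(x)):g(x)=s^2\}$, which is a smooth submanifold.

Conversely, let $x_0=0$, and suppose that $N=\spt S$ is an analytic submanifold near the origin. Its tangent plane there is Lagrangian and $R$-invariant, so it equals $\Pi\times\Pi^\perp$ for a subspace $\Pi\subset\R^3$. Since $\omega$ does not vanish on this plane, $\dim\Pi$ is $0$ or $2$.

By \eqref{support}, $N\setminus Z$ is the disjoint union of the relatively closed sets $G\setminus Z$ and $R(G)\setminus Z$, and $R$ exchanges them. Hence $N\setminus Z$ is disconnected in every small ball about the origin. If $\dim\Pi=0$, then $N$ is a graph over the $y$-space, and $N\setminus Z$ is a punctured $3$-ball. This is impossible, so after a rotation $\Pi=\{x_3=0\}$.

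Thus $(x',p)$, with $p=y_3$, are analytic coordinates on $N$. As $N$ is Lagrangian, $x_3\,dp-y'\cdot dx'=dw$ for an analytic function $w$ with $w(0)=0$. This gives \eqref{chart}, with $Dw(0)=0$ and $D^2w(0)=0$. By $R$-invariance $w$ is odd in $p$, and so $N\cap Z=\{p=0\}$. One of the halves $\{p>0\}$, $\{p<0\}$ coincides locally with $G\setminus Z$, which is dense in $G$. Replacing $x_3$ by $-x_3$ if necessary, we may assume that it is the first. Theorem \ref{fold} now proves the claim.

The regular set is open in $\Gamma$ by definition, and the dimension bound follows from Theorem [A](c). Finally, $|S|(B_r((x_0,0)))=2r^3\Theta(x_0,r)$ by \eqref{det}, and $S$ has multiplicity one almost everywhere. The statements about $\Theta$ therefore follow from Theorem [A](a) and the claim.
\end{proof}

\section{Area estimates and $C^1$ regularity}\label{s3}

In this section $n=3$, and we prove Theorem \ref{reflection}. The statement is local, so we fix a ball $B\Subset\Omega$. The first estimate combines the $4$-subharmonicity of $2$-convex functions, observed by Trudinger and Wang, with an integration by parts of the kind used in \cite{WY}.

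\begin{lem}\label{area}
Let $v$ be smooth and $2$-convex in $B$, with $0<\sigma_2\le1$, and let $V=|\det(I+iD^2v)|$. Then $\sigma_1-\sigma_3>0$ and
\begin{equation}\label{V}
V\le(1-\sigma_2)+(\sigma_1-\sigma_3).
\end{equation}
Moreover, for $B'\Subset B$,
$$\int_{B'}\big(|Dv|^4+\Delta v+V\big)\le C(B',B,\sup\nolimits_B|v|).$$
\end{lem}
\begin{proof}
Newton's inequalities give $\sigma_3\le\sigma_1\sigma_2/9<\sigma_1$. Hence \eqref{V} follows from \eqref{det}.

Let $\eta\ge0$ be a cut-off function. The identity $\int\eta\Delta v=\int v\Delta\eta$ bounds $\Delta v$ in $L^1_{loc}$. Since $|D^2v|\le\Delta v$, every eigenvalue of $D^2v$ is at least $-\Delta v/3$. Therefore
$$\dv(|Dv|^2Dv)=|Dv|^2\Delta v+2v_iv_jv_{ij}\ge\tfrac13|Dv|^2\Delta v\ge0 .$$
Testing with $\eta^4(v-\inf v)$ bounds $\int\eta^4|Dv|^4$. Testing with $\eta^4$ then bounds $\int\eta^4|Dv|^2\Delta v$.

The matrix $F=\Delta v\,I-D^2v$ is non-negative and divergence free, and its trace is $2\Delta v$. The cofactor matrix of $D^2v$ is $\sigma_2I-FD^2v$. Thus
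$$3\sigma_3=\dv\big(\sigma_2Dv-\tfrac12FD|Dv|^2\big),$$
and two integrations by parts give
$$3\int\eta\,\sigma_3=-\int\sigma_2\,Dv\cdot D\eta-\frac12\int|Dv|^2F^{ij}\eta_{ij}.$$
The right side is controlled by the previous bounds. By \eqref{V}, so is $\int\eta V$.
\end{proof}

\begin{lem}\label{approx}
There are smooth $2$-convex functions $u_j$ in $B$ such that $f_j=\sigma_2(D^2u_j)$ satisfies $0<f_j\le1$ and $f_j\to\chi_{\{u>0\}}$ a.e., and such that $u_j\to u$ uniformly, in $W^{1,2}_{loc}(B)$, and in $C^\infty_{loc}(B\cap\Omega(u))$.
\end{lem}
\begin{proof}
Let $\varphi_j$ and $\chi_j$ be the mollifications of $u$ and $\chi_{\{u>0\}}$ at scale $1/j$. Put $f_j=\frac1j+(1-\frac1j)\chi_j$. By \cite{CNS}, the problem $\sigma_2(D^2u_j)=f_j$ in $B$, $u_j=\varphi_j$ on $\partial B$, has a $2$-convex solution in $C^\infty(\overline B)$.

Write $B=B_r(a)$. By comparison, $u_j$ lies between $\varphi_j+|x-a|^2-r^2$ and the harmonic extension of its boundary values. By Lemma \ref{area}, the $u_j$ are bounded in $W^{1,4}_{loc}$, so they are locally equicontinuous. A subsequence therefore converges uniformly on $\overline B$. By Theorem [TW], its limit is $u$.

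For $v=u_i-u_j$ we have
$$\int\eta|Dv|^2=-\int\eta\,v\Delta v+\frac12\int v^2\Delta\eta\to0,$$
which gives the convergence in $W^{1,2}_{loc}$. On a compact subset of $B\cap\Omega(u)$ we have $f_j=1$ for large $j$, so Theorem [WY] gives the smooth convergence.
\end{proof}

Let $T_j$ be the current of integration over the graph of $Du_j$. By Lemma \ref{area} and the Federer--Fleming compactness theorem, a subsequence converges to a cycle $T$ in $B\times\R^3$, and
\begin{equation}\label{finite}
|T|(B'\times\R^3)<\infty\qquad\text{for }B'\Subset B.
\end{equation}
Over $\Omega(u)$ we have $T=[G]$. Let $M=T\res\{y\ne0\}$, and let $J$ be the value of the form $dx$ on the unit orienting $3$-vector of $M$.

\begin{lem}\label{limit}
We have $T=[\Lambda]+M$. The current $M$ is calibrated by $\omega$, and $J=0$ at $|M|$-almost every point over $\Lambda$.
\end{lem}
\begin{proof}
The sets $\{Du=0\}$ and $\Lambda$ differ by a null set. Indeed, $Du=0$ a.e.\ on $\Lambda$, while $D^2u\ne0$ in $\Omega(u)$. By Lemma \ref{approx},
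$$T(\phi\,dx)=\int\phi(x,Du(x))\,dx,\qquad\phi\in C_c(B\times\R^3).$$
Restricting this identity of measures to $Z$ gives $T\res Z=[\Lambda]$. Restricting it to $(\Lambda\times\R^3)\setminus Z$ gives the statement about $J$.

If $\phi\ge0$ has compact support disjoint from $Z$, then \eqref{V} gives
$$|T_j|(\phi)\le T_j(\phi\,\omega)+\int\phi(x,Du_j)(1-f_j)\,dx .$$
The last integral tends to $\int_\Lambda\phi(x,0)\,dx=0$. Hence $|T|(\phi)\le T(\phi\,\omega)$, which means that $M$ is calibrated.
\end{proof}

Since $R$ fixes $Z$ pointwise, the contribution of $\Lambda$ cancels in
$$S:=T-R_\#T=M-R_\#M .$$
The first expression shows that $S$ is a cycle. The second, together with \eqref{odd}, shows that $S$ is special Lagrangian and that $|S|=|M|+R_\#|M|$.

By \eqref{finite} and the lower mass bound in Theorem [A](a), the part of $\spt S$ over a compact subset of $B$ is bounded. In particular, $u$ is locally Lipschitz. It remains to exclude a jump of the gradient at $\Gamma$, which we do in two steps.

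\begin{lem}\label{vertical}
$M$ has no mass over $\Lambda$. Consequently $M=[G]$.
\end{lem}
\begin{proof}
Suppose otherwise. Since $\Sing S$ is a null set, there is a point $(x_0,y_0)\in\Reg S$, with $y_0\ne0$, in the support of $|M|\res(\Lambda\times\R^3)$. Near this point $\spt S$ is a connected analytic Lagrangian submanifold $N$. By the constancy theorem, $M$ is there a positive multiple of $[N]$.

The analytic function $J$ vanishes on a subset of $N$ of positive measure, hence on all of $N$. But $J>0$ on $G$. Thus $N$ lies over $\Lambda$, and $u=0$ on $N$.

On the graph of $Du_j$ we have $du_j=y\cdot dx$. Passing to the limit in Stokes' formula, we obtain
$$T\big((y\cdot dx)\wedge\beta\big)=-T(u\,d\beta)$$
for all smooth compactly supported $2$-forms $\beta$. It follows that the form $y\cdot dx=\sum y_k\,dx_k$ vanishes on $N$. Since $N$ is Lagrangian, the vector field $(0,y)$ is then tangent to $N$.

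Let $N'$ be a small connected piece of the analytic surface $N\cap\{|y|=|y_0|\}$, and put
$$E=\{(x,ty):(x,y)\in N',\ t>0\}.$$
This is a connected analytic submanifold which contains an open subset of $N$. By Lemma \ref{continuation}, $E\subset\spt S$. For $t\ge1$, the slice $E\cap\{|y|=t|y_0|\}$ has at least the area of $N'$, so $E$ has infinite volume. As $E$ lies over a compact subset of $B$, this contradicts \eqref{finite}.
\end{proof}

\begin{lem}\label{nojump}
If $\zeta_0=(x_0,y_0)\in\spt M$ and $u(x_0)=0$, then $y_0=0$.
\end{lem}
\begin{proof}
Suppose that $y_0\ne0$, and work in a ball about $\zeta_0$ in which $|y|\ge|y_0|/2$. There $M$ is an area minimizing cycle. We regard $u$ as a Lipschitz function on $M$, and write $\nabla$ for the tangential gradient.

Let $\lambda_i$ be the eigenvalues of $D^2u$ at a point of $\Omega(u)$. From $\sigma_2=1$ we get
$$(\sigma_1-\lambda_i)(1+\lambda_i^2)=\sigma_1-\sigma_3=1/J,\qquad J^{-2}=\prod_i(1+\lambda_i^2).$$
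The tangential part of the vector field $Y=(y,0)$ is $\nabla u$. In an eigenbasis of $D^2u$,
$$\dv_MY=\sum_i\frac{\lambda_i}{1+\lambda_i^2}=2J,\qquad
|\nabla u|^2=\sum_i\frac{y_i^2}{1+\lambda_i^2}\ge J^2|y|^2 .$$
By Lemma \ref{vertical}, these relations hold $|M|$-almost everywhere. The first variation formula for the fields $\phi Y$ therefore shows that $\Delta_Mu=2J$ weakly in the whole ball.

For $\delta>0$ let $v_\delta=(1-u/\delta)_+^2$. Then, weakly,
$$\Delta_Mv_\delta\ge\chi_{\{u<\delta\}}\Big(\frac{2|y|^2J^2}{\delta^2}-\frac{4J}{\delta}\Big)\ge-\frac2{|y|^2}\ge-C,$$
with $C$ independent of $\delta$. Since $\Delta_M|\zeta-\zeta_0|^2=6$, Theorem [A](b) applies to $v_\delta+C|\zeta-\zeta_0|^2$. As $v_\delta(\zeta_0)=1$, it gives
$$\tfrac43\pi r^3\le\int_{B_r(\zeta_0)}v_\delta\,d|M|+Cr^2\,|M|(B_r(\zeta_0)).$$
By Lemma \ref{vertical}, the integral tends to zero with $\delta$. The last term is $O(r^5)$, so we reach a contradiction for small $r$.
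\end{proof}

\begin{proof}[Proof of Theorem \ref{reflection}]
We know that $Du$ is locally bounded. By Lemma \ref{nojump}, it tends to zero as $x\in\Omega(u)$ approaches $\Gamma$. Hence $u\in C^1$, and \eqref{support} holds. The other assertions are contained in Lemmas \ref{approx}, \ref{limit} and \ref{vertical}.
\end{proof}

\section{Regularity up to the interface}\label{s4}

The function $w$ in \eqref{chart} is the partial Legendre transform of $u$; compare \cite{KN}. Like the change of coordinates in \cite{DL}, it fixes the interface. In addition, the variable $p=u_n$ is comparable to the distance from $\Gamma$ in the metric (SM), and in this variable the degeneracy disappears.

\begin{proof}[Proof of Theorem \ref{fold}]
For $p>0$ we have $du=y\cdot dx=d(pw_p-w)$. Since $u(0)=0$, it follows that
\begin{equation}\label{legendre}
u=pw_p-w .
\end{equation}
Let $W=w_{pp}$, and let the indices $i,j$ run from $1$ to $n-1$. Differentiating the identity $Du(x',w_p)=(-D'w,p)$, we see that $W\ne0$ for $p>0$, and that
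$$u_{nn}=\frac1W,\qquad u_{in}=-\frac{w_{ip}}W,\qquad u_{ij}=-w_{ij}+\frac{w_{ip}w_{jp}}W .$$
The right side of \eqref{legendre} vanishes for $p=0$ and is positive for $p>0$. Its $p$-derivative is $pW$. Hence $W>0$ for $p>0$.

Write $\sigma^{ij}(A)=\sigma_1(A)\delta_{ij}-A_{ij}$. Since
$$\sigma_2(D^2u)=u_{nn}\Delta'u-\sum_iu_{in}^2+\sigma_2(D'^2u),$$
the equation $\sigma_2(D^2u)=1$ becomes
\begin{equation}\label{weq}
\Delta'w+w_{pp}=w_{pp}\,\sigma_2(D'^2w)-\sigma^{ij}(D'^2w)\,w_{ip}w_{jp}.
\end{equation}
On $p=0$ we have $D'^2w=0$, so $w_{pp}=0$ there as well. The odd extension of $w$ in $p$ is therefore $C^{2,\alpha}$, and it still solves \eqref{weq}. The right side of \eqref{weq} is cubic in $D^2w$, and $D^2w(0)=0$. Thus the equation is uniformly elliptic near the origin, and $w$ is analytic there.

We next prove non-degeneracy. Differentiating \eqref{weq} twice in $p$ gives
\begin{align*}
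\Delta'W+W_{pp}={}&\partial_p^2\big(W\sigma_2(D'^2w)\big)-\sigma^{ij}(D'^2W)\,w_{ip}w_{jp}\\
&-4\sigma^{ij}(D'^2w_p)\,w_{ip}W_j-2\sigma^{ij}(D'^2w)\,(W_iW_j+w_{ip}W_{jp}).
\end{align*}
Every term contains $W$ or one of its derivatives. So $W$ solves a homogeneous linear equation with smooth coefficients, whose principal part at the origin is the Laplacian. Since $W>0$ for $p>0$ and $W=0$ for $p=0$, Hopf's lemma gives $w_{ppp}(0)>0$.

Put $h(x')=w_p(x',0)$ and $s=p^2$. Because $w$ is odd in $p$, \eqref{chart} and \eqref{legendre} take the form
$$x_n=h(x')+s\,b(x',s),\qquad u=p^3a(x',s).$$
Here $a$ and $b$ are analytic, with $3a(0)=2b(0)=w_{ppp}(0)>0$. Hence $(x',s)\mapsto x$ is an analytic diffeomorphism near the origin, which takes $\{s>0\}$ to $\{x_n>h(x')\}$. By the continuity of $Du$, every point of $\Omega(u)$ near the origin is obtained in this way. So $\Omega(u)$ is locally $\{x_n>h(x')\}$. Finally, $g=s\,a(x',s)^{2/3}$ is analytic, and its gradient does not vanish.
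\end{proof}

\section{Monotone solutions: the singular set is empty}\label{s5}

\begin{proof}[Proof of Theorem \ref{monotone}]
Let $G_j$, $\Lambda_j$ and $S_j$ correspond to the solutions $r_j^{-2}u(x_0+r_jx)$, where $r_j\to0$. Along a subsequence, $S_j$ converges to a tangent cone $C\ne0$, the mass measures converge, and $\chi_{\Lambda_j}$ converges weakly-$*$ to a function $\chi$ with values in $[0,1]$.

The cone $C$ is special Lagrangian. It has no mass on $Z$, because $\omega$ vanishes on $Z$. Put $t=y\cdot e$. By hypothesis, $|t|\ge\delta|y|$ on $\spt C$, and $[G_j]=S_j\res\{t>0\}$ on any bounded set for large $j$. It follows that
$$[G_j]\to C_+:=C\res\{t>0\},\qquad C=C_+-R_\#C_+ .$$
By Theorem \ref{reflection},
\begin{equation}\label{closed}
\partial\big(\chi[Z]+C_+\big)=0 .
\end{equation}

The link of $C$ is a stationary $2$-varifold in the unit sphere. On it, every linear function $\ell$ satisfies $\int\nabla\ell\cdot\nabla\phi=2\int\ell\phi$ for all Lipschitz $\phi$. Since $|y|\le|t|/\delta$, the functions $y_k\chi_{\{t>0\}}$ and $(y_k^2/t)\chi_{\{t>0\}}$ are Lipschitz on the link. We use the first as a test function for $\ell=y_k$ and the second for $\ell=t$. Subtracting the two identities, we obtain
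$$\int_{\{t>0\}}t^2\,|\nabla(y_k/t)|^2=0,\qquad k=1,2,3 .$$
Hence, on each component $N$ of $\Reg C\cap\{t>0\}$, the vector $y/|y|$ is a constant $\nu$, with $\nu\cdot e\ge\delta$.

A Lagrangian plane contained in $\R^3\times\R\nu$ contains $\nu^\perp\times\{0\}$. It is therefore spanned by this $2$-plane and a vector $(\nu\cos\vartheta,\nu\sin\vartheta)$, and $|\omega|=|\sin\vartheta|$ on it. So all tangent planes of $N$ equal $P_\nu=\nu^\perp\times\R\nu$. Being a cone, $N$ is an open subset of $P_\nu$. By Lemma \ref{continuation}, $P_\nu\subset\spt C$, and the multiplicity is constant on the connected set $P_\nu\setminus\Sing C$. We conclude that
$$C_+=\sum_{i=1}^m\ell_i\,\big[P_{\nu_i}\cap\{y\cdot\nu_i>0\}\big]$$
for some $m\ge1$ and positive integers $\ell_i$.

With the orientation given by $\omega$, the half-plane $P_\nu\cap\{y\cdot\nu>0\}$ has the same boundary as the half-space $\{x\cdot\nu>0\}\subset Z$. This is immediate for $\nu=e_3$, and follows in general by rotation. By \eqref{closed}, the function
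$$\chi+\sum_i\ell_i\,\chi_{\{x\cdot\nu_i>0\}}$$
is constant on $\R^3$. Comparing its values near $e$ and near $-e$, we find $\sum\ell_i\le1$. Thus $C$ is a plane of multiplicity one, and $\Theta(x_0,r)\to2\pi/3$. By Theorem \ref{main}, $x_0$ is regular.
\end{proof}

\begin{proof}[Proof of Corollary \ref{star}]
For $\beta>2$ close to $2$, the $C^2$ function $\psi=c\rho^\beta$ satisfies $\sigma_2(D^2\psi)<1$ in $\Omega$. At a positive maximum of $u-\psi$ we would have $u>0$ and $D^2u\le D^2\psi$, hence $\sigma_2(D^2\psi)\ge1$. Therefore $u\le\psi$.

Let $L$ be the Lipschitz constant of $\rho$, and fix $a>0$ with $\beta(1-La)>2$. For $|\xi|\le a$ and $\lambda<1$ close to $1$, the function
$$v(x)=\lambda^{-2}u\big(\lambda x+(1-\lambda)\xi\big)$$
is a solution in $\Omega$. On $\partial\Omega$ it satisfies
$$v\le c\lambda^{-2}\big(1-(1-La)(1-\lambda)\big)^\beta\le c .$$
By Lemma \ref{comparison}, $v\le u$. Differentiating at $\lambda=1$ gives
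$$x\cdot Du\ge a|Du|+2u .$$
Thus $u=0$ in $B_a$, and $u$ is non-decreasing along rays from the origin. Near any $x_0\in\Gamma$ we have $x_0\cdot Du\ge\frac a2|Du|$, so Theorem \ref{monotone} applies. The unit normal $\nu$ of $\Gamma$ satisfies $x\cdot\nu\ge a$, and hence $\Gamma$ is an analytic radial graph.
\end{proof}

\section{Convex solutions in all dimensions}\label{s6}

Throughout this section $u$ is as in Theorem \ref{convex}. By Theorem [TW], it is a viscosity solution of $\sigma_2(D^2u)=1$ in $\Omega(u)$. Convex viscosity solutions of this equation are smooth \cite{M,SY}. When $n\ge4$ the graph $G$ need not be minimal, but convexity provides coordinates on it in which the equation is uniformly elliptic.

We begin by excluding a jump of the gradient. We use barriers in thin cylinders, in the spirit of Mooney \cite{M}.

\begin{lem}\label{convexC1}
$u\in C^1(\Omega)$.
\end{lem}
\begin{proof}
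Otherwise, in suitable coordinates, $0\in\Gamma$ and $2ae_n$ is a subgradient of $u$ at $0$, for some $a>0$. Then $v=u-ax_n\ge a|x_n|$.

We first show that $u(x',0)=0$ for small $x'$. If not, $0$ is a boundary point of the convex set $\{x':u(x',0)=0\}$, and we may assume that $u(x',0)>0$ for $x_1>0$. Choose a smooth function $\phi$ on $\{|x'|\le1\}$ such that
$$|\phi|\le1,\quad\Delta'\phi>0,\quad\phi(0)>0,\quad\phi<0\ \text{ on }\{|x'|=1,\ x_1\le1/2\}.$$
A suitable harmonic function plus a small multiple of $|x'|^2-1$ has these properties. On the cylinder $\{|x'|\le r,\ |x_n|\le2h/a\}$, consider
$$\Psi=h\,\phi(x'/r)+\frac{a^2}{4h}\,x_n^2 .$$
The second term is at most $v/2$. On the boundary of the cylinder so is the first, provided $h$ is small depending on $r$. Moreover, $\Delta\Psi>0$ and
$$\sigma_2(D^2\Psi)=\frac{a^2}{2r^2}\,\Delta'\phi+O(h^2r^{-4})>1,$$
if first $r$ and then $h$ are chosen small. Theorem [TW] gives $\Psi\le v$ in the cylinder, which is false at the origin.

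So $u(x',0)=0$ near the origin, while $u>0$ for $x_n>0$. As $\tau\downarrow0$, the convex functions $u(x',\tau)/\tau$ converge locally uniformly to a convex function. Move the origin to a point where this limit is differentiable, and let $\ell(x')$ be its affine approximation there. Given $\e>0$, we can choose $r$ and then $\tau\le r$ so that
$$|u-x_n\ell|\le2\e r\tau\qquad\text{on }\{|x'|\le r,\ 0\le x_n\le\tau\}.$$
The function
$$\Psi=x_n\ell(x')+8\e r\tau\Big(\frac{|x'|^2}{r^2}+\Big(\frac{2x_n}\tau-1\Big)^2-\frac12\Big)$$
is larger than $u$ on the boundary of this cylinder and smaller than $u$ at its center. At an interior maximum of $u-\Psi$ we get $\sigma_2(D^2\Psi)\ge1$. But $\sigma_2(D^2\Psi)\le C(n)\e^2-|D'\ell|^2$, a contradiction for small $\e$.
\end{proof}

We now use the Legendre--Lewy transform of Chang and Yuan \cite{CY}. Let $\kappa=\sqrt{2/(n(n-1))}$ and
$$X=x+Du(x)/\kappa .$$
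This map is a homeomorphism onto an open set. It fixes $\Lambda$ pointwise and is a diffeomorphism on $\Omega(u)$. Its inverse is $x=D\Phi(X)$, where $\Phi$ is the Legendre transform of $|x|^2/2+u/\kappa$.

Outside $\Lambda$, the eigenvalues of $D^2\Phi$ are $(1+\lambda_i/\kappa)^{-1}$, where $\lambda_1\ge\dots\ge\lambda_n\ge0$ are those of $D^2u$. By the choice of $\kappa$, the equation $\sigma_2(D^2u)=1$ becomes
\begin{equation}\label{quotient}
\frac{\sigma_{n-1}}{\sigma_{n-2}}(D^2\Phi)=\frac1{n-1}.
\end{equation}
Since $\lambda_2^2\le\lambda_1\lambda_2\le1$, all but one of the eigenvalues of $D^2\Phi$ lie in $[c(n),1]$, and the remaining one lies in $[0,1]$. The matrices with this property form a compact subset of the cone $\{\sigma_1,\dots,\sigma_{n-1}>0\}$. On this cone the quotient in \eqref{quotient} is smooth, concave and strictly elliptic. We may thus regard \eqref{quotient} as a concave, uniformly elliptic equation.

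In particular, the components of
$$Y(X)=X-D\Phi(X)=Du(x)/\kappa$$
solve the linearized equation $a^{ij}\partial_{ij}Y=0$ outside $\Lambda$. This equation is uniformly elliptic, and $Y$ vanishes continuously on $\Gamma$. We need two boundary estimates for such equations.

\smallskip
\noindent{\bf Theorem [B].} {\em Let $v_1,v_2$ solve the same uniformly elliptic equation $a^{ij}v_{ij}=0$ in a domain, and vanish continuously on an open portion of its boundary.
\begin{enumerate}[(a)]
\item If this portion is Lipschitz and $v_1,v_2>0$, then $v_1/v_2$ is locally H\"older continuous up to it.
\item If this portion is $C^{1,\alpha_0}$, then for some $\alpha>0$ the function $v_1$ differs from an affine function by $O(|X-X_1|^{1+\alpha})$ at each point $X_1$ of the portion, locally uniformly in $X_1$.
\end{enumerate}}

For (a) see \cite{FGMS,DS}. Part (b) is Krylov's estimate, in the form proved in \cite{LZ}. The use of (a) in obstacle problems goes back to Athanasopoulos and Caffarelli \cite{AC}.

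\begin{lem}\label{C2a}
$\Gamma$ is locally $C^{1,\alpha}$, and $\Phi$ is locally $C^{2,\alpha}$ up to $\Gamma$ from outside $\Lambda$. The vector $Y/|Y|$ extends continuously to $\Gamma$ as the outer normal $\nu$ of $\Lambda$, and $D^2\Phi=I-\nu\otimes\nu$ on $\Gamma$.
\end{lem}
\begin{proof}
Let $B_\delta(a)\subset\Lambda$ and $x_0\in\Gamma$. By convexity, $(x-a)\cdot Du\ge\delta|Du|$, and $Du\ne0$ in $\Omega(u)$. Hence, with $e=x_0-a$, we have $e\cdot Y\ge\frac\delta2|Y|>0$ outside $\Lambda$, near $x_0$.

The complement of the convex set $\Lambda$ is locally a Lipschitz domain. We apply Theorem [B](a) to $Y_k+Ce\cdot Y$ and $e\cdot Y$, with $C$ large. It shows that $Y/|Y|$ extends to $\Gamma$ as a H\"older continuous unit vector field $\nu$. Since $(z-x)\cdot Du(x)\le0$ for all $z\in\Lambda$, each $\nu(X_1)$ is an outer normal to $\Lambda$ at $X_1$. A convex hypersurface with a H\"older continuous field of outer normals is $C^{1,\alpha}$.

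By Theorem [B](b), $Y$ has a first order expansion at each $X_1\in\Gamma$. As $Y=0$ on $\Gamma$ and $Y/|Y|\to\nu=\nu(X_1)$, this expansion reads
$$Y(X)=m\,\big(\nu\cdot(X-X_1)\big)\,\nu+O(|X-X_1|^{1+\alpha}),\qquad X\notin\Lambda,$$
with $m\ge0$. The convexity of $\Phi$ gives $m\le1$. Therefore, outside $\Lambda$,
$$\Phi=P_{X_1}+O(|X-X_1|^{2+\alpha}),$$
where $P_{X_1}$ is a quadratic polynomial with Hessian $I-m\,\nu\otimes\nu$.

Blowing up at $X_1$, we see that $P_{X_1}$ solves \eqref{quotient}. The quotient is strictly decreasing in $m$, and equals $1/(n-1)$ when $m=1$. Hence $m=1$.

Finally, let $X\notin\Lambda$, and let $X_1\in\Gamma$ be its nearest point, at distance $d$. We apply the Evans--Krylov estimate \cite{CC} to $\Phi-P_{X_1}$ in $B_{d/2}(X)$. After decreasing $\alpha$ if necessary, it gives
$$|D^2\Phi(X)-D^2P_{X_1}|+d^\alpha[D^2\Phi]_{C^\alpha(B_{d/4}(X))}\le Cd^\alpha .$$
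Together with the H\"older continuity of $\nu$, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{convex}]
Take $x_0=0$ and $\nu(0)=e_n$. By Lemma \ref{C2a}, the map $X\mapsto(D\Phi,\kappa Y)$ is a $C^{1,\alpha}$ parametrization of $\overline G$ near the origin. Its differential at $0$ is
$$\xi\mapsto\big((\xi',0),(0,\kappa\xi_n)\big).$$
So $X\mapsto(x',p)$, with $p=u_n$, is a local $C^{1,\alpha}$ diffeomorphism. It takes $\Gamma$ to $\{p=0\}$ and the exterior of $\Lambda$ to $\{p>0\}$.

The function $w=px_n-u$ vanishes on $\{p=0\}$ and satisfies $dw=x_n\,dp-D'u\cdot dx'$. Hence \eqref{chart} holds, $w$ is $C^{2,\alpha}$ up to $p=0$, and $Dw(0)=0$, $D^2w(0)=0$. By Lemma \ref{convexC1} and Theorem \ref{fold}, the origin is a regular point.
\end{proof}

\end{document}
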